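\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\lp}[2]{\Vert #1 \Vert_{#2}}
\newcommand{\nm}[1]{\Vert #1 \Vert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Global Regularity for NLW in $(5+1)$ Dimensions]
{Global Regularity for General Non-Linear Wave Equations:
The Borderline Dimension $(5+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sterbenz proved global well-posedness for wave equations with generic quadratic derivative non-linearities and small data in the critical Besov space $\dot B^{s_c,1}$, in $(6+1)$ and higher dimensions. We settle the case $(5+1)$, which he left open. Data which are small in $H^s\times H^{s-1}$ for any $s>s_c$ give global scattering solutions, with no weights, angular regularity or null structure. The result is sharp in three ways. Smooth data which are arbitrarily small in $\dot B^{s_c,1}$ can blow up, the $H^s$ norm need not stay bounded in time, and no value of $s$ suffices in lower dimensions.
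\end{abstract}

\maketitle

\section{Introduction}

This paper concerns small solutions of systems of wave equations on $\R^{n+1}$ of the following three types, which are modeled on the Yang--Mills, wave--maps and Maxwell--Dirac equations:
\begin{gather}
\Box A = A\,DA + A^3 , \tag{YM}\\
\Box\phi = D\phi\,D\phi , \tag{WM}\\
\Box\psi = A\,D\psi , \qquad \Box A = D\psi\,D\psi . \tag{MD}
\end{gather}
Here $\Box=-\partial_t^2+\Delta$ and $D=(\partial_t,\nabla)$. The unknowns are vector valued, and each product stands for an arbitrary multilinear expression with constant coefficients. We write $\phi$ for the full unknown and $\phi[t]=(\phi(t),\partial_t\phi(t))$. The systems are invariant under $\phi\mapsto\lambda^\sigma\phi(\lambda\,\cdot)$, with $\sigma=1$, $\sigma=0$ and $\sigma=(\frac12,1)$ respectively. The critical regularity is therefore $s_c=\frac n2-\sigma$, understood componentwise.

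We ask when smallness in a translation invariant, $L^2$ based norm implies global regularity. We denote by $B^{s,q}$ and $\dot B^{s,q}$ the $L^2$ based Besov spaces with $\ell^q$ summation.

For localized data, global solutions are provided by Klainerman's vector field method \cite{K85}. Without localization, derivative non-linearities of degree three or more can be treated by Strichartz estimates, but this argument does not reach quadratic ones (see \cite{FW}). In the quadratic case, Tataru \cite{T} proved local well-posedness for $\Box\phi=|\nabla\phi|^2$ when $n\geq5$ and $s>s_c$. Building on this, Sterbenz \cite{S1} proved global well-posedness, persistence of regularity and scattering for all three types, when $n\geq6$ and the data are small in $\dot B^{s_c,1}\times\dot B^{s_c-1,1}$. His sums over the distance $d$ to the light cone carry a factor $d^{(n-5)/4}$ and diverge for $n=5$, and he suggested that the statement itself might fail there. The sequel \cite{S2} treats $n=4$ under an assumption of angular regularity, which is not translation invariant. In the negative direction, Liu and Wang \cite{LW} adapted Lindblad's examples \cite{Li} to prove ill-posedness for (WM) in $H^{s_c}=B^{s_c,2}$ when $n=5$. This does not decide the $\ell^1$ problem.

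As far as we know, global regularity for $n=5$ was open even for data small in $H^s$ with $s$ large. We prove it for all $s>s_c$. Set:
\[
\cH^r=\dot H^{s_c+r}\times\dot H^{s_c+r-1},\qquad E_\delta=\cH^{-\delta}\cap\cH^{\delta}.
\]
If $n=5$, $s>s_c$ and $\delta>0$ is small, then $H^s\times H^{s-1}\subset E_\delta\subset\dot B^{s_c,1}\times\dot B^{s_c-1,1}$.

\begin{thm}[Global well-posedness]\label{gwp}
Let $n=5$ and $0<\delta\leq\frac18$. For each system of type YM, WM or MD there are $\epsilon_0,C>0$ with the following property. If $\lp{\phi[0]}{E_\delta}\leq\epsilon_0$, there is a global solution with $\phi[\cdot]\in C(\R;E_\delta)$ and:
\begin{equation}\label{bound}
\sup_t\lp{\phi[t]}{E_{\delta/2}}\leq C\lp{\phi[0]}{E_\delta}.
\end{equation}
If also $\phi[0]\in\cH^r$ with $r>\delta$, then $\phi[\cdot]\in C(\R;\cH^r)$. For $C_c^\infty$ data, $\phi$ is the classical smooth solution. Any two of these solutions satisfy:
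\begin{equation}\label{lip}
\sup_t\lp{\phi[t]-\tilde\phi[t]}{E_{\delta/2}}\leq C\lp{\phi[0]-\tilde\phi[0]}{E_\delta},
\end{equation}
so $\phi$ is unique as a limit of smooth solutions.
\end{thm}

\begin{thm}[Scattering]\label{scat}
Let $\phi$ be one of these solutions, with $\phi[0]\in\cH^r$ for some $r\geq\delta$. There are free waves $\phi^\pm$ such that, for every $-\delta<r'<r$, the solution is bounded in $\cH^{r'}$ and:
\[
\lim_{t\to\pm\infty}\lp{\phi[t]-\phi^\pm[t]}{\cH^{r'}}=0.
\]
In particular $\phi$ scatters in $\dot B^{s_c,1}\times\dot B^{s_c-1,1}$.
\end{thm}

Both theorems stop just short of what holds for $n\geq6$. This is forced by the equations.

\begin{thm}[Sharpness]\label{sharp}
Let $n=5$. There is a system of type WM such that, for every $\epsilon>0$:
\begin{enumerate}
\item Some $C_c^\infty$ data of norm at most $\epsilon$ in $B^{s_c,1}\times B^{s_c-1,1}$ have no smooth solution on $[0,\epsilon]\times\R^5$.
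\item For each $s>s_c$, some data of norm at most $\epsilon$ in $H^s\times H^{s-1}$ have a global solution, given by Theorem \ref{gwp}, with $\sup_{t>0}\lp{\phi(t)}{\dot H^s}=\infty$.
\end{enumerate}
Statement (1) also holds for a system of type YM.
\end{thm}

Rescaling the data in (1) shows that neither of the two norms defining $E_\delta$ can be replaced by the critical Besov norm. Our examples are systems, and we make no blowup claim for scalar equations or for type MD. Together with \cite{S1} and two classical examples, the theorems answer our question for type WM in every dimension.

\begin{cor}\label{class}
Let $n\geq2$, $s\in\R$ and $1\leq q\leq\infty$. The following are equivalent:
\begin{enumerate}
\item Every system of type WM has a global smooth solution for all $C_c^\infty$ data which are sufficiently small in $B^{s,q}\times B^{s-1,q}$.
\item Either $n\geq5$ and $s>\frac n2$, or $n\geq6$, $s=\frac n2$ and $q=1$.
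\end{enumerate}
\end{cor}

The difficulty for $n=5$ is that a wave of frequency $1$ and size $\epsilon$ can amplify a wave of high frequency $\lambda$ by an arbitrarily large factor. The $Low\times High$ interaction is thus not a perturbation. We show that the amplification is at most $C\lambda^{C\epsilon^2}$, in three steps. First, the Lorentz space form of the endpoint Strichartz estimate makes the contributions of the different angles square summable. Second, dispersion makes time scales almost orthogonal once their ratio exceeds a power of $\lambda$, so that passing from $\ell^2$ to $\ell^1$ costs only $(\log\lambda)^{1/2}$. Third, a second order expansion of the propagator, as in rough path theory, bounds it by the exponential of the square of $C\epsilon(\log\lambda)^{1/2}$. The remaining interactions gain a power of $\lambda$ which absorbs this loss. The blowup example uses the amplification twice in succession.

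\section{Preliminary Notation}

We take $n=5$ until the proof of Corollary \ref{class}. We fix $\delta$ and set:
\[
\kappa=\frac{\delta}{13},\qquad p=\frac2{1+\kappa}<2,\qquad[\lambda]=\max(\lambda,\lambda^{-1}).
\]
Implicit constants may depend on $\delta$ and on the system. The parameters $\lambda,\mu,\nu,d$ are dyadic. A function has \emph{frequency $\lambda$} if its spatial Fourier transform is supported where $|\xi|\sim\lambda$. We write $\mu\ll\lambda$ if $\mu/\lambda$ is below a fixed small absolute constant.

It is convenient to work with a first order system. Let $u$ be the vector formed by the functions $|\nabla|^{-\sigma}(\partial_t\pm i|\nabla|)\phi$, so that $\lp{u(t)}{\dot H^{3/2+r}}\sim\lp{\phi[t]}{\cH^r}$. We also use the names $\cH^r$ and $E_\delta$ for the corresponding norms of $u$. Each component of $u$ carries a sign $\iota=\pm1$, and we set $\cL=\partial_t-i\iota|\nabla|$ and $U(t)=e^{it\iota|\nabla|}$. All three types of system become:
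\begin{equation}\label{sys}
\cL u=\cN(u)=\cB(u,u)+|\nabla|^{-1}(u^3).
\end{equation}
Here $u^3$ is a cubic form, possibly zero, and $\cB$ is symmetric and complex bilinear. Each component of $\cB(u,v)$ is a finite sum of terms $m_0(m_1u^a\cdot m_2v^b)$. The $m_i$ are Fourier multipliers, smooth off the origin and homogeneous of degree $k_i$, with:
\[
k_1,k_2\geq0,\qquad k_0=-k_1-k_2\geq-1.
\]
Indeed, up to symmetry, $(k_0,k_1,k_2)$ is $(-1,0,1)$ for YM, $(0,0,0)$ for WM, and $(-\frac12,0,\frac12)$ or $(-1,\frac12,\frac12)$ for MD. We allow arbitrary complex data for \eqref{sys}.

Since $H^3$ is an algebra and $|\xi|^{-1}\in L^2_{loc}$, the map $\cN$ is a bounded polynomial on $H^4$. So \eqref{sys} is locally well posed in $H^4$, with holomorphic dependence on the data. By the Sobolev and H\"older inequalities, $\cN:\dot H^{3/2}\to L^{5/2}$ is continuous, and:
\begin{equation}\label{gron}
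\lp{\cN(u)}{L^2}\leq C\big(\lp{u}{\dot H^{3/2}\cap\dot H^4}\big)\,\lp{u}{H^1}.
\end{equation}

\section{Multipliers and Function Spaces}

Let $\varphi$ be an even bump function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $P_\lambda=\varphi(|\nabla|/\lambda)-\varphi(2|\nabla|/\lambda)$ and $u_\lambda=P_\lambda u$. We denote by $\tilde P_\lambda$ a wider smooth cutoff, equal to $1$ on the frequencies under consideration. The \emph{profile} of $u$ is $u^\flat(t)=U(-t)u(t)$. With $S_d=\varphi(-i\partial_t/d)$, the modulation cutoffs are defined by:
\[
(Q_{\leq d}u)^\flat=S_du^\flat,\qquad Q_{>d}=1-Q_{\leq d},\qquad Q_d=Q_{\leq d}-Q_{\leq d/2}.
\]
They are bounded on $L^q(L^2)$.

For dyadic $\theta\leq1$, take a standard smooth partition of unity on $\mathbb S^4$, subordinate to boundedly overlapping caps of radius $\theta$ with centers $\omega$. Let $P^\theta_\omega$ be the associated multipliers, and set:
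\[
\lp{f}{L^\infty_\theta}=\sup_\omega\lp{P^\theta_\omega f}{L^\infty}.
\]
For other $\theta>0$ we use the largest dyadic number not exceeding $\min(1,\theta)$. We also need the translation invariant norms:
\[
f^{**}(m)=\sup_{|E|=m}\frac1m\int_E|f|,\qquad N_m(f)=\big((|f|^2)^{**}(m)\big)^{1/2}.
\]
Clearly $f^{**}(m)\leq N_m(f)\leq m^{-1/2}\lp{f}{L^2}$ and $(fg)^{**}(m)\leq N_m(f)N_m(g)$. The Lorentz norms satisfy:
\begin{equation}\label{lor}
\lp{f}{L^{2,1}}\sim\sum_{m\in2^{\mathbb Z}}m^{1/2}f^{**}(m),\qquad
\lp{f}{L^{4,2}}^2\sim\sum_{m\in2^{\mathbb Z}}m^{1/2}N_m(f)^2.
\end{equation}
In particular $L^{4,2}\cdot L^{4,2}\subset L^{2,1}\subset L^2$.

\begin{lem}[Multiplier bounds]\label{mult}
Consider functions of frequency $\lambda$, and let $\theta\leq1$.
\begin{enumerate}
\item $\lp{f}{L^\infty_\theta}\lesssim f^{**}(\lambda^{-5}\theta^{-4})$. Comparable values of $\theta$ give equivalent norms.
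\item If $d\gtrsim\lambda\theta^2$, then $Q_d$ is bounded on $L^1(L^\infty_\theta)$, and
$\lp{Q_du}{L^1(L^\infty_\theta)}\lesssim d^{-1}\lp{Q_d\cL u}{L^1(L^\infty_\theta)}$.
\end{enumerate}
\end{lem}

\begin{proof}
The symbol of $P^\theta_\omega\tilde P_\lambda$ is a bump adapted to a box of size $\lambda\times(\lambda\theta)^4$. Its kernel is therefore $O(1)$ in $L^1$ and $O(\lambda^5\theta^4)$ in $L^\infty$, which gives (1). On this box, $|\xi|-\omega\cdot\xi$ and its rescaled derivatives are $O(\lambda\theta^2)$. Hence $U(s)$ has norm $\lesssim(1+|s|\lambda\theta^2)^C$ on $L^\infty_\theta$. Both $Q_d$ and the operator taking $Q_d\cL u$ to $d\,Q_du$ have the form $F\mapsto\int k(s)U(s/d)F(t-s/d)\,ds$ with a fixed Schwartz function $k$. This gives (2).
\end{proof}

For a right continuous function $v$ on an interval, with values in a Banach space, let:
\[
\lp{v}{V^q}=\sup_t\nm{v(t)}+\sup_{t_0<\dots<t_N}\Big(\sum_k\nm{v(t_k)-v(t_{k-1})}^q\Big)^{1/q}.
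\]
H\"older's inequality gives:
\begin{equation}\label{interp}
\lp{v}{V^p}\lesssim\lp{v}{V^1}^\kappa\lp{v}{V^2}^{1-\kappa}.
\end{equation}
We use two standard facts. The first is Young's inequality \cite{Y}. If $X$ is continuous and $\frac1q+\frac1r>1$, then for any bounded bilinear product:
\begin{equation}\label{young}
\Big\Vert\int_{t_0}^t v\cdot dX\Big\Vert_{V^q}\lesssim\lp{v}{V^r}\lp{X}{V^q}.
\end{equation}
The second is the embedding $V^p\subset U^2$ for $p<2$ (see \cite{KoT}, \cite{HHK}). It states that each $v\in V^p(\R;L^2)$ is a sum $\sum_l\gamma_lv_l$ with $\sum_l|\gamma_l|\lesssim\lp{v}{V^p}$, where each $v_l$ is an \emph{atom}. An atom is a finite sum $\sum_k1_{I^k}f^k$ with disjoint intervals $I^k$, which may be half--lines, and $\sum_k\lp{f^k}{L^2}^2\leq1$.

For functions of frequency $\lambda$ we define:
\begin{gather*}
\lp{u}{F_\lambda}=\lambda^{3/2}\lp{u^\flat}{V^p(L^2)},\qquad
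\lp{u}{Z_\lambda}=\sum_d\lp{Q_du}{L^1(L^\infty_{\sqrt{d/\lambda}})},\\
\lp{u}{G_\lambda}=\lp{u}{F_\lambda}+\lp{u}{Z_\lambda},\qquad
\lp{u}{X}^2=\sum_d d\,\lp{Q_{>d}u}{L^2(L^2)}^2.
\end{gather*}
The seminorm $Z_\lambda$ is a variant of the outer block norms of \cite{T} and \cite{S1}. Variation spaces were applied to the division problem for wave--maps in \cite{CH}. By Lemma \ref{mult} and \eqref{lor}, with $m=\lambda^{-3}d^{-2}$ for $d\leq\lambda$ and a geometric series for $d>\lambda$, we have:
\begin{equation}\label{Zsource}
\sum_d d^{-1}\lp{Q_dF}{L^1(L^\infty_{\sqrt{d/\lambda}})}\lesssim\lambda^{3/2}\lp{F}{L^1(L^{2,1})}.
\end{equation}
Consequently:
\begin{equation}\label{duh}
\lp{u}{G_\lambda}\lesssim\lambda^{3/2}\big(\lp{u(0)}{L^2}+\lp{\cL u}{L^1(L^{2,1})}\big).
\end{equation}

\section{Strichartz estimates}

The operator $U(t)\tilde P_\lambda$ maps $L^1$ to $L^\infty$ with norm $O(\lambda^3|t|^{-2})$. Real interpolation with the $L^2$ bound gives:
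\begin{equation}\label{disp}
\lp{U(t)\tilde P_\lambda f}{L^{4,2}}\lesssim\lambda^{3/2}|t|^{-1}\lp{f}{L^{4/3,2}},
\end{equation}
and hence the same bound from $L^{4/3}$ to $L^4$. The endpoint estimate of Keel and Tao, in its Lorentz space form \cite[Theorem 10.1]{KT}, reads $\lp{U(t)\tilde P_\lambda f}{L^2(L^{4,2})}\lesssim\lambda^{3/4}\lp{f}{L^2}$.

\begin{lem}[$F_\lambda$ Strichartz estimates]
If $u$ has frequency $\lambda$, then:
\begin{equation}\label{str}
\Big(\sum_d d^{-1}\lp{u}{L^2(L^\infty_{\sqrt{d/\lambda}})}^2\Big)^{1/2}
\lesssim\lambda^{3/4}\lp{u}{L^2(L^{4,2})}\lesssim\lp{u}{F_\lambda}.
\end{equation}
\end{lem}

\begin{proof}
The first inequality follows from Lemma \ref{mult}(1) and \eqref{lor}, in the same way as \eqref{Zsource}. The second holds for atoms by the Keel--Tao estimate, and hence in general.
\end{proof}

With $L^4$ in place of $L^{4,2}$ the sum in \eqref{str} would not be controlled. This square sum is our substitute for the factor $d^{(n-5)/4}$.

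\section{Structure of the $F_\lambda$ spaces}

For a function $Y$ with values in a Banach space, put:
\[
|Y|_I^2=\iint_{I\times I}\frac{\nm{Y(t)-Y(s)}^2}{|t-s|^2}\,ds\,dt.
\]
The kernel $k_d$ of $S_d$ has integral $1$ and satisfies $\sum_d d\,|k_d(s)|\lesssim s^{-2}$. Applying Cauchy--Schwarz to $(1-S_d)Y(t)=\int k_d(s)(Y(t)-Y(t-s))\,ds$, we get:
\begin{equation}\label{gag}
\sum_d d\,\lp{(1-S_d)Y}{L^2}^2\lesssim|Y|_\R^2.
\end{equation}

We use the following \emph{Whitney partition} of an interval $I=(t_1,t_2)\neq\R$. Let $y(t)=\log_2\frac{t-t_1}{t_2-t}$, omitting a factor if it is infinite. Let $I_j=\{|y-j|\leq1\}$ and $\chi_j=\chi(y-j)$, where $\chi\in C_c^\infty(-1,1)$ is non-negative and its integer translates sum to $1$. Then $\sum_j\chi_j=1_I$, neighboring $I_j$ have comparable lengths, and $|\dot\chi_j|\lesssim|I_j|^{-1}$. It follows that:
\begin{equation}\label{chi}
\sup_t\int_\R\frac{|\chi_j(t)-\chi_j(s)|^2}{|t-s|^2}\,ds\lesssim|I_j|^{-1},\qquad|\chi_j|_\R\lesssim1.
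\end{equation}
The measure $|t-s|^{-2}ds\,dt$ is M\"obius invariant. Computing with $I=(0,\infty)$, we see that it gives mass $O(2^{-|j-k|})$ to $I_j\times I_k$ when $|j-k|\geq3$. By Cauchy--Schwarz:
\begin{equation}\label{orth}
\iint_{I_j\times I_k}\frac{a(t)b(s)}{|t-s|}\,ds\,dt\lesssim2^{-|j-k|/2}\lp{a}{L^2(I_j)}\lp{b}{L^2(I_k)},\qquad|j-k|\geq3.
\end{equation}

A free wave cut off sharply in time has infinite $X$ norm. The next lemma says that it is nevertheless very close to $X$ in the Strichartz norm. It is a logarithmic estimate in the spirit of Brezis and Gallouet \cite{BG}.

\begin{lem}[$F_\lambda$ decomposition]\label{dec}
Let $\lp{u}{F_\lambda}\leq1$ and $K\geq2$. Then $u=u'+u''$, where both terms have frequency $\lambda$ and:
\[
\lambda^{3/2}\big(\lp{u'}{X}+\lp{u'}{L^\infty(L^2)}\big)\lesssim(\log K)^{1/2},\qquad
\lambda^{3/4}\lp{u''}{L^2(L^{4,2})}\lesssim K^{-1}.
\]
\end{lem}

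\begin{proof}
Rescale to $\lambda=1$ and let $L=4\log_2K$. Fix an interval $I$ with its Whitney partition. Define $T_j:L^2\to L^2(I_j;L^{4,2})$ by $T_jf=U(t)\tilde P_1f$, and let $\mathcal Y$ be the $\ell^2$ sum of the target spaces. Its dual is the $\ell^2$ sum of the spaces $L^2(I_j;L^{4/3,2})$. For $G=(G_j)\in\mathcal Y^*$ and $|j-k|\geq3$, estimates \eqref{disp} and \eqref{orth} give $|\langle T_j^*G_j,T_k^*G_k\rangle|\lesssim2^{-|j-k|/2}\nm{G_j}\nm{G_k}$. We use this for $|j-k|>L$, and Cauchy--Schwarz for the other pairs, to obtain:
\begin{equation}\label{dual}
\Big\Vert\sum_jT_j^*G_j\Big\Vert_{L^2}^2\lesssim L\sum_j\lp{T_j^*G_j}{L^2}^2+K^{-2}\lp{G}{\mathcal Y^*}^2.
\end{equation}
The square root of the right hand side is comparable to the dual of the following norm on $\mathcal Y$:
\[
z\mapsto\inf_{(f_j)}\Big\{L^{-1/2}\Big(\sum_j\lp{f_j}{L^2}^2\Big)^{1/2}+K\lp{z-(T_jf_j)_j}{\mathcal Y}\Big\}.
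\]
By Hahn--Banach and \eqref{dual}, this norm of $(T_jf)_j$ is $O(\lp{f}{L^2})$. So for each $f\in L^2$ there are $f_j$ with:
\[
\sum_j\lp{f_j}{L^2}^2\lesssim L\lp{f}{L^2}^2,\qquad\sum_j\nm{T_j(f-f_j)}^2\lesssim K^{-2}\lp{f}{L^2}^2.
\]

It suffices to prove the lemma when $u^\flat=\tilde P_1\sum_k1_{I^k}f^k$ comes from an atom. Apply the above to each pair $(I^k,f^k)$, and set $(u')^\flat=\tilde P_1\sum_{k,j}\chi^k_jf^k_j$. At each time at most two of the $\chi^k_j$ are non-zero. This gives the $L^\infty(L^2)$ bound and the bound for $u''$. For the same reason:
\[
|(u')^\flat|_\R^2\lesssim\sum_{k,j}|\chi_j^k|_\R^2\,\lp{f^k_j}{L^2}^2\lesssim L,
\]
and \eqref{gag} gives the $X$ bound.
\end{proof}

\section{Interlude: A borderline linear evolution}

The next result replaces Picard iteration for the $Low\times High$ interaction. The last step of its proof is the standard argument for linear rough differential equations, see Lyons \cite{Ly} and Davie \cite{D}. Rough paths in the interaction picture of a dispersive equation appear in Gubinelli \cite{G}. The point here is that the first two iterated integrals cost only one power of $\log K$.

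\begin{prop}\label{ode}
Let $\cA(t)$, $t\in I_*$, be a norm continuous family of bounded operators on a Hilbert space, where $I_*$ is an interval. Suppose that $\cA=\dot Y+W$ with $Y\in C^1$, and that for some $K\geq2$ and some function $a\geq0$:
\begin{equation}\label{hyp}
\nm{\cA(t)\cA(s)}+\nm{\cA(t)^*\cA(s)}\leq K\,\frac{a(t)a(s)}{|t-s|}.
\end{equation}
Put $e(I)=|Y|_I^2+\lp{W}{L^1(I)}^2+\lp{a}{L^2(I)}^2$ and assume $e(I_*)<\infty$. Let $t_0\in I_*$, and let $\dot\Phi=\cA\Phi$, $\Phi(t_0)=1$. Then, in operator norm and with an absolute constant $C$:
\begin{align}
\Big\Vert\int_{t_0}^t\cA\Big\Vert_{V^2(I_*)}^2&\leq C\,e(I_*)\log K,\label{ode1}\\
\lp{\Phi}{V^2(I_*)}+\lp{\Phi^{-1}}{V^2(I_*)}&\leq CK^{Ce(I_*)}.\label{ode2}
\end{align}
\end{prop}

\begin{proof}
We may assume that $I_*$ is compact. The function $e$ is superadditive and continuous in the endpoints of $I$. Put $L=\log_2K$ and:
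\[
X_I=\int_I\cA,\qquad\XX_I=\iint_{s<t,\ s,t\in I}\cA(t)\cA(s)\,ds\,dt.
\]

\emph{Step 1: $\nm{X_I}^2\lesssim Le(I)$.} This implies \eqref{ode1}. If $\bar Y_J$ is the mean of $Y$ over an interval $J$, then Jensen's inequality gives:
\begin{equation}\label{poin}
\lp{Y-\bar Y_J}{L^2(J)}^2\leq|J|\,|Y|_J^2.
\end{equation}
Take the Whitney partition of $I$, and let $X_j=\int\chi_j\cA$ and $e_j=e(I_j)$. Then $\sum_je_j\leq2e(I)$. Since $\int\chi_j\dot Y=-\int\dot\chi_j(Y-\bar Y_{I_j})$, we have $\nm{X_j}^2\lesssim e_j$. Together with \eqref{hyp} and \eqref{orth}, this yields:
\begin{equation}\label{cot}
\nm{X_j^*X_k}+\nm{X_jX_k}\lesssim\min(1,K2^{-|j-k|/2})\,(e_je_k)^{1/2}.
\end{equation}
The sum of the right hand side over $j,k$ is $O(Le(I))$. Now use $\nm{X_I}^2=\nm{X_I^*X_I}$.

\emph{Step 2: $\nm{\XX_I}\lesssim Le(I)$.} Write $\XX_I=\sum_{j,k}\XX_{jk}$, where:
\[
\XX_{jk}=\iint_{s<t}(\chi_j\cA)(t)\,(\chi_k\cA)(s)\,ds\,dt.
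\]
If $|j-k|\geq3$, this equals $X_jX_k$ or $0$, and \eqref{cot} applies. Let $|j-k|\leq2$ and $J=I_j\cup I_k$. It suffices to prove $\nm{\XX_{jk}}\lesssim Le(J)$.

By Step 1, the integrals of $\dot Y$ and $W$ over subintervals of $J$ are $O((Le(J))^{1/2})$. Integrating by parts, this remains true after inserting $\chi_j$ or $\chi_k$. So the terms of $\XX_{jk}$ which contain a factor $W$ are $O(L^{1/2}e(J))$.

For the term with two factors $\dot Y$, normalize $\bar Y_J=0$, and put $Y_j=\chi_jY$ and $g_j=\dot\chi_jY$. Then $\chi_j\dot Y=\dot Y_j-g_j$, and the term equals:
\[
\int\dot Y_jY_k-\int g_jY_k+\int Y_jg_k+\iint_{s<t}g_j(t)g_k(s)\,ds\,dt.
\]
The last three integrals are $O(e(J))$ by \eqref{poin}. In the first, decompose both factors with the operators $S_d-S_{d/2}$. Only comparable frequencies interact, so Bernstein's inequality and \eqref{gag} give the bound $|Y_j|_\R|Y_k|_\R$. Finally, by \eqref{chi} and \eqref{poin}:
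\[
|Y_j|_\R^2+|Y_k|_\R^2\lesssim|Y|_J^2+|J|^{-1}\lp{Y}{L^2(J)}^2\lesssim e(J).
\]

\emph{Step 3.} Let $h(I)=C_0Le(I)+|I|/|I_*|$, with $C_0$ so large that $\nm{X_I}^2+\nm{\XX_I}\leq h(I)$. For $I=[s,t]$, put $\Phi_I=\Phi(t)\Phi(s)^{-1}$ and $R_I=\Phi_I-1-X_I-\XX_I$. We claim that:
\begin{equation}\label{rem}
\nm{R_I}\leq20\,h(I)^{3/2}\qquad\text{whenever }h(I)\leq10^{-3}.
\end{equation}
Since $\cA$ is bounded, $R_I=O(|I|^3)$. So \eqref{rem} holds when $h(I)$ is below some positive threshold, which may depend on $\cA$ and $I_*$. It therefore suffices to prove \eqref{rem} for $h(I)=\eta\leq10^{-3}$, assuming it for intervals with $h\leq\eta/2$.

Split $I$ into a left part and a right part, indexed by $-$ and $+$, on which $h$ takes the same value. This value is at most $\eta/2$. From $\Phi_I=\Phi_+\Phi_-$ and $\XX_I=\XX_-+\XX_++X_+X_-$ we find:
\begin{multline*}
R_I=(R_-+R_+)+(X_+\XX_-+\XX_+X_-+\XX_+\XX_-)\\
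+\big((X_++\XX_+)R_-+R_+(\Phi_--1)\big).
\end{multline*}
The three groups are bounded by $15\eta^{3/2}$, $\eta^{3/2}$ and $\eta^{3/2}$ respectively. This proves \eqref{rem}.

Thus $\nm{\Phi_I^{\pm1}-1}\leq4h(I)^{1/2}$ when $h(I)\leq10^{-3}$. Every subinterval of $I_*$ is a union of at most $1+10^3h(I_*)$ consecutive intervals of this kind. Hence $\nm{\Phi_I^{\pm1}-1}\leq C\exp(Ch(I_*))\,h(I)^{1/2}$ for all $I$. Superadditivity of $h$ now gives \eqref{ode2}.
\end{proof}

\section{Some bilinear decompositions}

We record a form of the angular decompositions of \cite{T} and \cite{S1}. Let $f,g$ be scalar functions of frequencies $\mu\ll\lambda$, with signs $\iota_1,\iota_2$, and give their product a sign $\iota_0$. For input frequencies $\eta$ and $\xi$, the modulation of the product is the sum of the input modulations and:
\[
\Omega=\iota_1|\eta|+\iota_2|\xi|-\iota_0|\xi+\eta|.
\]
If $\iota_0=\iota_2$, then $|\Omega|\sim\mu\,\angle(\iota_1\eta,\iota_2\xi)^2$. In this case we set, for dyadic $\alpha\leq1$:
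\[
\Pi_{\leq\alpha}(f,g)=\sum_{\angle(\iota_1\omega,\iota_2\omega')\leq10\alpha}P^\alpha_\omega f\cdot P^\alpha_{\omega'}g.
\]
The symbol of this operator is $1$ at angles up to $8\alpha$ and $0$ at angles beyond $12\alpha$. If $\iota_0\neq\iota_2$, then $|\Omega|\sim\lambda$, and we set $\Pi_{\leq1}(f,g)=fg$ and $\Pi_{\leq\alpha}=0$ for $\alpha<1$. In both cases $\Pi_{\leq1}$ is the full product. We put:
\[
\Pi_\alpha=\Pi_{\leq\alpha}-\Pi_{\leq\alpha/2},\qquad\Pi_{>\alpha}=\Pi_{\leq1}-\Pi_{\leq\alpha}.
\]

We have $|\Omega|\gtrsim\mu\alpha^2$ on the support of $\Pi_{>\alpha}$, and $\min(|\Omega|,\mu)\sim\mu\alpha^2$ on the support of $\Pi_\alpha$. Let $d_\alpha=c\mu\alpha^2$, with $c$ a small dyadic constant. For space--time functions $A,B$ of frequencies $\mu,\lambda$ it follows that:
\begin{align}
Q_{\leq d_\alpha}\Pi_{>\alpha}(Q_{\leq d_\alpha}A,Q_{\leq d_\alpha}B)&=0,\label{supp1}\\
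Q_{\leq d_\alpha}\Pi_\alpha(A-A^\alpha,Q_{\leq d_\alpha}B)&=0,\label{supp2}
\end{align}
where $A^\alpha$ is the sum of $Q_dA$ over $\min(d,\mu)\sim\mu\alpha^2$. By the definition of $Z_\mu$:
\begin{equation}\label{Aalpha}
\sum_\alpha\lp{A^\alpha}{L^1(L^\infty_\alpha)}\lesssim\lp{A}{Z_\mu}.
\end{equation}

\begin{lem}[Fixed time bounds]
Let $\theta\leq1$ and $m=\lambda^{-5}\theta^{-4}$. Then:
\begin{align}
\lp{\Pi_{\leq\alpha}(f,g)}{L^2}+\lp{\Pi_\alpha(f,g)}{L^2}&\lesssim\lp{f}{L^\infty_\alpha}\lp{g}{L^2},\label{b1}\\
\lp{\Pi_{\leq\alpha}(f,g)}{L^\infty_\theta}&\lesssim\lp{f}{L^\infty_\alpha}\lp{g}{L^\infty_\theta},&&\alpha\mu/\lambda\lesssim\theta\lesssim\alpha,\label{b2}\\
\lp{\Pi_{>\alpha}(f,g)}{L^\infty_\theta}&\lesssim N_m(f)N_m(g),&&\theta\lesssim\alpha.\label{b3}
\end{align}
\end{lem}

\begin{proof}
In each term of $\Pi_{\leq\alpha}$, the angle between $\xi$ and $\xi+\eta$ is $O(\alpha\mu/\lambda)$. So the terms are almost orthogonal, which gives \eqref{b1}. It also follows that only $O(1)$ terms contribute to a given output cap of radius $\theta\lesssim\alpha$. Applying Lemma \ref{mult}(1) to these terms and to $fg$ gives \eqref{b3}. If moreover $\alpha\mu/\lambda\lesssim\theta$, then only $O(1)$ of the pieces $P^\theta_\omega g$ contribute to that cap, which gives \eqref{b2}.
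\end{proof}

For fixed $\mu$ we have $\lp{f}{L^\infty_\alpha}=O(\alpha^2\lp{f}{L^2})$. Hence $fg=\sum_\alpha\Pi_\alpha(f,g)$, with absolute convergence in $L^2$.

\section{Inductive Estimates I: The $Low\times High$ interaction}

In this section $\mu\ll\lambda$, and $A\in G_\mu$ is continuous in time with values in $L^2$. If $B$ has frequency $\lambda$, each term of $\cB(A,B)$ has the form:
\[
(\mu/\lambda)^{k_1}M_0(M_1A^a\cdot M_2B^b),
\]
where the $M_i$ are spatial convolutions with kernels bounded in $L^1$. They commute with our multipliers and are bounded in all our norms. In the proofs we may therefore replace $\cB(A,B)$ by a product $AB$ of scalar functions with arbitrary signs. Define operators on $L^2$ by:
\[
\cA_\lambda[A](t)f=2\,U(-t)\,\cB\big(A(t),U(t)\tilde P_\lambda f\big).
\]
They are norm continuous in $t$.

\begin{lem}[Structure of the generator]\label{gen}
One has $\cA_\lambda[A]=\dot Y+W$ with $Y\in C^1$, $\nm{Y(t)-Y(s)}\leq y(t,s)$ and $\nm{W(t)}\leq w(t)$. The functions $y,w$ do not depend on $\lambda$. With $a(t)=\mu^{3/4}\lp{A(t)}{L^4}$, they satisfy:
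\begin{equation}\label{gen1}
\Big(\iint_{\R^2}\frac{y(t,s)^2}{|t-s|^2}\,ds\,dt\Big)^{1/2}+\lp{w}{L^1}+\lp{a}{L^2}\lesssim\lp{A}{G_\mu}.
\end{equation}
Moreover $\nm{\cA_\lambda[A](t)}\lesssim\mu^{1/2}a(t)$. If $A',\mu',a'$ is a second such triple, then:
\begin{equation}\label{gen2}
\nm{\cA_\lambda[A](t)\,\cA_\lambda[A'](s)}+\nm{\cA_\lambda[A](t)^*\cA_\lambda[A'](s)}
\lesssim\frac{\lambda^{3/2}}{(\mu\mu')^{3/4}}\,\frac{a(t)a'(s)}{|t-s|}.
\end{equation}
\end{lem}

\begin{proof}
The bound for $a$ is \eqref{str}, and the pointwise bound is Bernstein's inequality. For \eqref{gen2}, multiplication by $A'(s)$ maps $L^2$ to $L^{4/3}$, the propagator between times $s$ and $t$ maps this to $L^4$ by \eqref{disp}, and multiplication by $A(t)$ or its conjugate maps back to $L^2$.

Let $\cA^\alpha$ be the operator obtained by replacing the product with $\Pi_\alpha$. By \eqref{b1}, $\nm{\cA^\alpha(t)}\lesssim\lp{A(t)}{L^\infty_\alpha}$. Set:
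\[
W=\sum_\alpha S_{d_\alpha}\cA^\alpha,\qquad\dot Y=\sum_\alpha(1-S_{d_\alpha})\cA^\alpha.
\]
Both series converge uniformly. By \eqref{supp2} with $B$ a free wave, we may replace $A$ by $A^\alpha$ in $S_{d_\alpha}\cA^\alpha$. So we can take $w=C\sum_\alpha|k_{d_\alpha}|*\lp{A^\alpha}{L^\infty_\alpha}$, which is bounded in $L^1$ by \eqref{Aalpha}.

For $\tau>0$, let $\Gamma_{\tau,\alpha}=(1-S_{d_\alpha})1_{[0,\tau]}$. Its $L^1$ norm is $O(\min(\tau,d_\alpha^{-1}))$, and $Y(t)-Y(t-\tau)=\sum_\alpha(\Gamma_{\tau,\alpha}*\cA^\alpha)(t)$. So we can take $y$ symmetric, with $y(t,t-\tau)=C\sum_\alpha(|\Gamma_{\tau,\alpha}|*\lp{A}{L^\infty_\alpha})(t)$. Then:
\[
\tau^{-1/2}\lp{y(t,t-\tau)}{L^2_t}\lesssim\sum_\alpha[\tau d_\alpha]^{-1/2}\,d_\alpha^{-1/2}\lp{A}{L^2(L^\infty_\alpha)}.
\]
By Schur's test and \eqref{str}, the right hand side is $O(\lp{A}{F_\mu})$ in $L^2(d\tau/\tau)$.
\end{proof}

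\begin{prop}[Division with a small loss]\label{div}
Let $B\in F_\lambda$, and let $z$ solve $\cL z=\cB(A,B)$ with $z(0)=0$. Then:
\begin{align}
\lambda^{3/2}\lp{z^\flat}{V^1}&\lesssim(\lambda/\mu)^{3/4}\lp{A}{G_\mu}\lp{B}{F_\lambda},\label{div1}\\
\lp{z}{G_\lambda}&\lesssim(\lambda/\mu)^{\kappa}\lp{A}{G_\mu}\lp{B}{F_\lambda}.\label{div2}
\end{align}
\end{prop}

We rescale to $\lambda=1$ and normalize $\lp{A}{G_\mu}=\lp{B}{F_1}=1$. Put $K=\mu^{-4}$ and $L=\log K$.

\begin{proof}[Proof of \eqref{div1} and of the $F_\lambda$ part of \eqref{div2}]
By \eqref{str}, $\lp{AB}{L^1(L^2)}\lesssim\mu^{-3/4}$, which gives \eqref{div1}. Next, $2z^\flat=\int_0^t\cA_1[A]B^\flat$. By Lemma \ref{gen} and \eqref{ode1}, the primitive of $\cA_1[A]$ is $O(L^{1/2})$ in $V^2$. Thus \eqref{young} gives $\lp{z^\flat}{V^2}\lesssim L^{1/2}$. By \eqref{interp}, $\lp{z}{F_1}\lesssim\mu^{-3\kappa/4}L^{1/2}\lesssim\mu^{-\kappa}$.
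\end{proof}

\begin{proof}[Proof of the $Z_\lambda$ part of \eqref{div2}]
By Lemma \ref{mult}(2), it suffices to show:
\begin{equation}\label{Zgoal}
\sum_d d^{-1}\lp{Q_d(AB)}{L^1(L^\infty_{\sqrt d})}\lesssim L^{3/2}.
\end{equation}
Write $A=A'+A''$ and $B=B'+B''$ as in Lemma \ref{dec}, with the above $K$. By \eqref{Zsource}, the product $AB''$ contributes $O(\mu^{-3/4}K^{-1})$. It remains to treat $AB'$. Note that $\lp{B'}{L^2(L^{4,2})}\lesssim1$ and $\lp{A'}{L^2(L^{4,2})}\lesssim\mu^{-3/4}$.

For each $d$, let $\alpha(d)$ be the smallest dyadic $\alpha\leq1$ with $d_\alpha\geq2d$, and let $\beta(d)$ be the smallest with $d_\alpha\geq2Kd$. In either case take the value $1$ if there is no such $\alpha$. In the $d$-th term of \eqref{Zgoal} we split:
\[
AB'=\Pi_{\leq\alpha(d)}(A,B')+\sum_{\alpha(d)<\alpha\leq\beta(d)}\Pi_\alpha(A,B')+\Pi_{>\beta(d)}(A,B').
\]

\emph{Small angles.} We have $\alpha(d)\sim\min(1,\sqrt{d/\mu})$, so \eqref{b2} applies with $\theta=\min(1,\sqrt d)$. Discarding $Q_d$, and using Cauchy--Schwarz and \eqref{str}, we bound this contribution by:
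\[
\sum_d d^{-1}\lp{A}{L^2(L^\infty_{\sqrt{d/\mu}})}\lp{B'}{L^2(L^\infty_{\sqrt d})}\lesssim1.
\]

\emph{Intermediate angles.} Each $\alpha$ occurs for $O(L)$ values of $d$, and for these $Q_d=Q_dQ_{\leq d_\alpha}$. Lemma \ref{mult}(1) gives $d^{-1}\lp{f}{L^\infty_{\sqrt d}}\lesssim\lp{f}{L^2}$. By \eqref{supp2} and \eqref{b1}, the contribution is bounded by:
\[
L\sum_\alpha\Big(\lp{A}{L^2(L^\infty_\alpha)}\lp{Q_{>d_\alpha}B'}{L^2(L^2)}+\lp{A^\alpha}{L^1(L^\infty_\alpha)}\lp{B'}{L^\infty(L^2)}\Big).
\]
This is $O(L^{3/2})$, by Cauchy--Schwarz, \eqref{str}, \eqref{Aalpha} and Lemma \ref{dec}.

\emph{Large angles.} This term is present only if $\beta(d)<1$, and then $d'=d_{\beta(d)}\sim Kd$. Write $\Pi=\Pi_{>\beta(d)}$ and $Q=Q_{>d'}$. By \eqref{supp1}:
\[
Q_d\Pi(A,B')=Q_d\big(\Pi(A'',B')+\Pi(A',QB')+\Pi(QA',B')-\Pi(QA',QB')\big).
\]
Put $n_d(F)=d^{-1/2}\lp{N_{d^{-2}}(F)}{L^2_t}$. By \eqref{b3}, a term $\Pi(F_1,F_2)$ contributes $O(n_d(F_1)n_d(F_2))$. By \eqref{lor}, the sequence $n_d(F)$ has $\ell^2$ norm $O(\lp{F}{L^2(L^{4,2})})$. Also $n_d(QF)\leq d^{1/2}\lp{Q_{>d'}F}{L^2(L^2)}$, and this has $\ell^2$ norm $O(K^{-1/2}\lp{F}{X})$. The sum over $d$ is therefore bounded by:
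\[
\mu^{-3/4}K^{-1}+(\mu^{-3/4}+\mu^{-3/2})(L/K)^{1/2}+\mu^{-3/2}L/K\lesssim1.\qedhere
\]
\end{proof}

\section{Inductive Estimates II: The global bound}

By time reversal we consider only positive times. Let $J=[0,T)$ with $T\leq\infty$, and let $u\in C(\R;\dot H^{3/2})$ solve $\cL u=1_J\cN(u)$. In other words, $u$ is a solution on $J$, continued as a free wave. Put:
\[
c_\lambda=\lp{u_\lambda}{G_\lambda},\qquad c^0_\lambda=\lambda^{3/2}\lp{u_\lambda(0)}{L^2},\qquad c_\lambda^*=\sum_{\nu\gtrsim\lambda}(\lambda/\nu)^{1/4}c_\nu.
\]

\begin{prop}\label{apriori}
There are $\varepsilon_1,C>0$, independent of $T$, such that if $\varepsilon\leq\varepsilon_1$ and:
\begin{equation}\label{boot}
c_\lambda\leq\varepsilon[\lambda]^{-8\kappa}\quad\text{for all }\lambda,
\end{equation}
then:
\begin{equation}\label{main}
c_\lambda\leq C[\lambda]^{5\kappa}c^0_\lambda+C\varepsilon[\lambda]^{-\kappa}c^*_\lambda.
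\end{equation}
\end{prop}

\begin{proof}
\emph{The balanced terms.} Define $R_\lambda$ by $P_\lambda\cN(u)=2\sum_{\mu\ll\lambda}\cB(u_\mu,u_\lambda)+R_\lambda$. We claim that $r_\lambda=\lambda^{3/2}\lp{R_\lambda}{L^1(L^{2,1})}$ satisfies:
\begin{equation}\label{bal}
r_\lambda\lesssim\sum_{\nu\gtrsim\lambda}\sum_{\mu\leq\nu}\Big(\frac\lambda\nu\Big)^{1/2}\Big(\frac\mu\nu\Big)^{1/4}c_\mu c_\nu\lesssim\varepsilon[\lambda]^{-8\kappa}c_\lambda^*.
\end{equation}
The second inequality follows from \eqref{boot}, since $8\kappa<\frac14$. For the first, there are three kinds of terms. In each we place two factors in $L^2(L^{4,2})$ using \eqref{str}.

The terms $P_\lambda\cB(u_\mu,u_\nu)$ with $\mu\sim\nu\gtrsim\lambda$ contribute $(\lambda/\nu)^{3/2+k_0}c_\mu c_\nu$, and $k_0\geq-1$.

Next come the commutators $P_\lambda\cB(u_\mu,u_\nu)-\cB(u_\mu,P_\lambda u_\nu)$ with $\mu\ll\lambda\sim\nu$. The fundamental theorem of calculus gives $\lp{[P_\lambda,f]g}{L^{2,1}}\lesssim\lambda^{-1}\lp{\nabla f}{L^{4,2}}\lp{g}{L^{4,2}}$. So these terms contribute $(\mu/\lambda)(\lambda/\mu)^{3/4}c_\mu c_\nu$.

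Finally, there are cubic terms with frequencies $\mu'\leq\mu\leq\nu$ and $\nu\gtrsim\lambda$. Since $\sum_{\mu'\leq\mu}\lp{u_{\mu'}}{L^\infty(L^\infty)}\lesssim\mu$, they contribute $\lambda^{1/2}\mu^{1/4}\nu^{-3/4}c_\mu c_\nu$. This proves \eqref{bal}.

\emph{The very low frequencies.} Let $v=\lambda^{3/2}u_\lambda^\flat$. On $J$ we have:
\begin{equation}\label{veq}
v(t)=v(0)+\sum_{\mu\ll\lambda}\int_0^t\cA_\lambda[u_\mu]\,v+\lambda^{3/2}\int_0^tR_\lambda^\flat.
\end{equation}
We write this as:
\[
v=g+\int_0^t\cA v,\qquad\cA=\sum_{\lambda^{-1}\leq\mu\ll\lambda}\cA_\lambda[u_\mu].
\]
The frequencies $\mu$ included in $g$ satisfy $\mu\leq[\lambda]^{-1}$, so that $(\lambda/\mu)^\kappa c_\mu\leq\varepsilon\mu^{6\kappa}$. By \eqref{div2} and \eqref{bal}:
\begin{equation}\label{gbound}
\lp{g}{V^p(J)}\lesssim c^0_\lambda+\varepsilon[\lambda]^{-6\kappa}c^*_\lambda.
\end{equation}

\emph{The non-perturbative part.} We claim that, on $J$:
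\begin{equation}\label{vbound}
\lp{v}{V^p}\lesssim[\lambda]^{4\kappa}\lp{g}{V^p}.
\end{equation}
If $\lambda\leq1$ then $\cA=0$, so let $\lambda>1$. We sum Lemma \ref{gen} over $\mu$. This shows that Proposition \ref{ode} applies to $\cA$, with $K=C\lambda^3$ and $e(\R)\lesssim(\sum_\mu c_\mu)^2\lesssim\varepsilon^2$. For any $t_0\in J$, with $\Phi(t_0)=1$:
\begin{equation}\label{voc}
v(t)=\Phi(t)\Big(v(t_0)+\int_{t_0}^t\Phi^{-1}\,dg\Big).
\end{equation}
Take $t_0=0$. By \eqref{ode2} and \eqref{young}, $\lp{v}{V^2}\lesssim\lambda^{C\varepsilon^2}\lp{g}{V^p}$, and we choose $\varepsilon_1$ so that $C\varepsilon^2\leq\kappa$. By \eqref{div1}, $\lp{v-g}{V^1}\lesssim\lambda^{3/2}\lp{v}{V^p}$. Hence \eqref{interp} yields:
\[
\lp{v}{V^p}\lesssim\lp{g}{V^p}+\big(\lambda^{3/2}\lp{v}{V^p}\big)^\kappa\big(\lambda^\kappa\lp{g}{V^p}\big)^{1-\kappa}.
\]
Since $\lp{v}{V^p}$ is finite, \eqref{vbound} follows. This bounds $\lp{u_\lambda}{F_\lambda}$.

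\emph{The $Z_\lambda$ norm.} We use \eqref{duh}, and \eqref{div2} with $B=1_Ju_\lambda$, to get:
\[
\lp{u_\lambda}{Z_\lambda}\lesssim r_\lambda+\sum_{\mu\ll\lambda}(\lambda/\mu)^\kappa c_\mu\lp{u_\lambda}{F_\lambda}\lesssim r_\lambda+[\lambda]^\kappa\lp{u_\lambda}{F_\lambda}.
\]
Combining this with \eqref{bal}, \eqref{gbound} and \eqref{vbound} gives \eqref{main}.
\end{proof}

We now fix $\varepsilon\leq\varepsilon_1$ small. Suppose that \eqref{boot} holds and that $u(0)\in\cH^r$ with $r\geq\delta$. If $c_\lambda=O(\lambda^{-\rho})$ for $\lambda\geq1$, with $\rho>0$, then \eqref{main} improves $\rho$ to $\min(r-5\kappa,\rho+\kappa)$. After finitely many steps, and using \eqref{bal} and \eqref{gbound}, we obtain for $\lambda\geq1$:
\begin{equation}\label{high}
c_\lambda=O(\lambda^{5\kappa-r}),\qquad r_\lambda=O(\lambda^{-r-3\kappa}),\qquad\lp{g}{V^p}=O(\lambda^{-r}).
\end{equation}
The constants depend on $r$ and the data, but not on $T$.

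\begin{proof}[Proof of Theorem \ref{gwp}]
\emph{Smooth data.} Let $u(0)\in H^\infty$ with $\lp{u(0)}{E_\delta}\leq4\epsilon_0$. For $T$ less than the lifespan of the $H^4$ solution, let $M(T)=\sup_\lambda[\lambda]^{8\kappa}c_\lambda$, computed with $J=[0,T)$.

Products of $H^3$ functions lie in $W^{2,1}\cap W^{2,3}$, and $L^1\cap L^3\subset L^{2,1}$. Hence $\lambda^{3/2}\lp{P_\lambda\cN(u(t))}{L^{2,1}}=O([\lambda]^{-1/2})$, locally uniformly in $t$. By \eqref{duh}, $M$ is finite and continuous, and $M(0)\lesssim\epsilon_0$. If $M(T)\leq\varepsilon$, then \eqref{main} and $\delta=13\kappa$ give $M(T)\lesssim\lp{u(0)}{E_\delta}+\varepsilon M(T)$. For small $\epsilon_0$, continuity shows that throughout the lifespan:
\begin{equation}\label{M}
M(T)\leq C\lp{u(0)}{E_\delta}\leq\varepsilon.
\end{equation}
By \eqref{high}, the solution is bounded in $\dot H^s$ for every $s\geq\frac32$. By \eqref{gron} and Gronwall's inequality, its $L^2$ norm is bounded on bounded time intervals. So it is global and smooth. Since $8\kappa>\delta/2$, estimate \eqref{M} implies \eqref{bound}.

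\emph{Differences.} Let $u(0)\neq\tilde u(0)$ be $H^\infty$ data of norm at most $\epsilon_0$. Consider the data $u(0)+\zeta(\tilde u(0)-u(0))$, for complex $\zeta$ in the disc of radius $3\epsilon_0/\lp{\tilde u(0)-u(0)}{E_\delta}\geq\frac32$. The solution at time $t$ is holomorphic in $\zeta$, and is $O(\epsilon_0)$ in $E_{\delta/2}$. The Schwarz lemma gives \eqref{lip}.

By density, the solution map extends to all small data in $E_\delta$, preserving \eqref{bound} and \eqref{lip}. The limits solve \eqref{sys}, because $\cN$ is continuous on $\dot H^{3/2}$. By Fatou's lemma, the $G_\lambda$ norm is lower semicontinuous under bounded, locally uniform convergence in $C(\R;L^2)$. So the limits satisfy \eqref{boot} with $T=\infty$, and all the estimates of this section apply to them.

\emph{Persistence of regularity.} Let $I\subset[0,\infty)$ be an interval of length one. By the pointwise bound in Lemma \ref{gen}, $\cA_\lambda[u_\mu]$ satisfies \eqref{hyp} on $I$ with $K=C(2+\mu)$. Its primitive on $I$ is therefore $O(c_\mu\log^{1/2}(2+\mu))$ in $V^2$, and it is $O(\mu^{1/2}c_\mu)$ in $V^1$. By \eqref{interp} it is $O([\mu]^\kappa c_\mu)$ in $V^p$. These bounds sum to $O(\varepsilon)$, uniformly in $\lambda$. Now \eqref{veq} and \eqref{young} give:
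\[
\lp{v}{V^p(I)}\lesssim\lp{v(\inf I)}{L^2}+r_\lambda+\varepsilon\lp{v}{V^p(I)}.
\]
Absorbing the last term and iterating, we find for every $t_0>0$:
\begin{equation}\label{local}
\sup_{0\leq t\leq t_0}\lambda^{3/2}\lp{u_\lambda(t)}{L^2}\leq C^{1+t_0}(c^0_\lambda+r_\lambda).
\end{equation}
By \eqref{bal}, $r_\lambda\lesssim[\lambda]^{-16\kappa}$. Thus $\sum_\lambda u_\lambda$ converges in $E_\delta$, uniformly on $[0,t_0]$. If $u(0)\in\cH^r$, then by \eqref{high} it also converges uniformly in $\cH^r$. This gives the stated continuity.
\end{proof}

\section{Scattering}

\begin{proof}[Proof of Theorem \ref{scat}]
We keep the notation of the last section, with $T=\infty$. The majorants $y,w,a$ of Lemma \ref{gen} do not depend on $\lambda$, and their sums over all $\mu$ are finite in the norms \eqref{gen1}. By dominated convergence, the quantity $e([t_0,\infty))$ associated with $\cA$ tends to zero as $t_0\to\infty$, uniformly in $\lambda$.

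Given $\eta>0$, we can therefore choose $t_0$ so that \eqref{voc}, \eqref{ode2} and \eqref{young} give, for all $\lambda\geq1$:
\[
\sup_{t\geq t_0}\lp{v(t)}{L^2}\lesssim\lambda^\eta\big(\lp{v(t_0)}{L^2}+\lp{g}{V^p}\big).
\]
With \eqref{local} and \eqref{high}, this shows that $\sup_{t\geq0}\lambda^{3/2}\lp{u_\lambda(t)}{L^2}=O(\lambda^{\eta-r})$ for $\lambda\geq1$. For $\lambda\leq1$ we have $v=g$, and the same quantity is $O(\lambda^\delta)$ by \eqref{gbound}. Hence $\sum_\lambda u_\lambda^\flat(t)$ converges in $\cH^{r'}$, uniformly in $t\geq0$, whenever $-\delta<r'<r$. Each $u^\flat_\lambda$ has finite $p$-variation, and so has a limit as $t\to\infty$. Therefore $u^\flat(t)$ is bounded and converges in $\cH^{r'}$.
\end{proof}

\section{Counterexamples}

The system in Theorem \ref{sharp} is:
\begin{equation}\label{ex}
\begin{split}
-\Box\phi_1&=0,\\
-\Box\phi_2&=2\,\partial_t\phi_1\,\partial_t\phi_2,\\
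-\Box\phi_3&=2\,\partial_t\phi_2\,\partial_t\phi_3-(\partial_t\phi_3)^2+|\nabla\phi_3|^2.
\end{split}
\end{equation}
The last equation is linearized by Nirenberg's substitution $\psi=1-e^{\phi_3}$ (see \cite{K80}). Thus $\phi_2$ and $\psi$ both solve an equation of the form:
\begin{equation}\label{lin}
\mathcal P\psi:=(\partial_t^2-\Delta-2b\,\partial_t)\psi=0,
\end{equation}
with $b=\partial_t\phi_1$ and $b=\partial_t\phi_2$ respectively. A smooth solution of \eqref{ex} must have $\psi<1$.

We study \eqref{lin} by the geometric optics construction of Lax \cite{La}. Fix $T>0$ and $x_0\in\R^5$. Denote the integral of $b$ over the light ray which reaches $(T,x_0)$ in the direction $\omega\in\mathbb S^4$ by:
\[
\Psi[b](\omega)=\int_0^Tb\big(t,x_0-(T-t)\omega\big)\,dt.
\]
We write $\hat\xi=\xi/|\xi|$.

\begin{lem}[High frequency limit]\label{wkb}
Let $b$ be real, smooth and bounded with all its derivatives on $[0,T]\times\R^5$. Let $h\in C_c^\infty(\{1<|\xi|<2\})$. There are solutions $\psi_\lambda\in C^\infty([0,T];H^\infty)$ of \eqref{lin} such that, as $\lambda\to\infty$:
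\begin{enumerate}
\item For $s\geq\frac52$, $\limsup\lambda^{5/2-s}\lp{\psi_\lambda[0]}{B^{s,1}\times B^{s-1,1}}\leq C_s\lp{h}{L^2}$, where $C_s$ depends only on $s$.
\item $\psi_\lambda(T,x_0+y/\lambda)\to\int e^{iy\cdot\xi}e^{\Psi[b](\hat\xi)}h(\xi)\,d\xi$, boundedly and pointwise in $y$.
\item Uniformly for $\omega$ in any compact set disjoint from $\{\hat\xi:\xi\in\operatorname{supp}h\}$:
\[
\Psi[\partial_t\psi_\lambda](\omega)\to\int\frac{e^{\Psi[b](\hat\xi)}}{1-\omega\cdot\hat\xi}\,h(\xi)\,d\xi.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\vartheta=(x-x_0)\cdot\xi+(T-t)|\xi|$ and $\mathcal T=\partial_t+\hat\xi\cdot\nabla-b$. Then:
\[
\mathcal P(e^{i\lambda\vartheta}a)=e^{i\lambda\vartheta}(-2i\lambda|\xi|\,\mathcal Ta+\mathcal Pa).
\]
Solve $\mathcal Ta_0=0$ and $2i|\xi|\mathcal Ta_1=\mathcal Pa_0$, with $a_0=1$ and $a_1=0$ at $t=0$. These amplitudes are bounded with all their derivatives for $1<|\xi|<2$, and $a_0(T,x_0,\xi)=e^{\Psi[b](\hat\xi)}$. Put:
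\[
\tilde\psi_\lambda=\int e^{i\lambda\vartheta}(a_0+\lambda^{-1}a_1)h\,d\xi,\qquad\text{so that}\qquad\mathcal P\tilde\psi_\lambda=\lambda^{-1}\int e^{i\lambda\vartheta}(\mathcal Pa_1)h\,d\xi.
\]
For any amplitude $a$ with bounded derivatives, and any $k\geq0$:
\begin{equation}\label{osc}
\Big\Vert\int e^{i\lambda\vartheta}ah\,d\xi\Big\Vert_{H^k_x}=O(\lambda^{k-5/2}).
\end{equation}
To see this, expand $ah$ in a Fourier series in $\xi$ on a large cube. The coefficients decay rapidly, uniformly in $(t,x)$, and Plancherel's theorem applies to each term.

Let $\psi_\lambda$ be the exact solution with the same Cauchy data as $\tilde\psi_\lambda$. By \eqref{osc} and energy estimates, $(\psi_\lambda-\tilde\psi_\lambda)[t]=O(\lambda^{-1/2})$ in $H^4\times H^3$. So the difference and its time derivative tend to zero uniformly, and it suffices to consider $\tilde\psi_\lambda$. Statement (2) is then immediate.

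The data are those of the free wave $\int e^{i\lambda\vartheta}h\,d\xi$, apart from an additional term of the form \eqref{osc} in $\partial_t\psi_\lambda(0)$. That term is $O(\lambda^{s-7/2})$ in $B^{s-1,1}$, so Plancherel's theorem gives (1).

On the ray with direction $\omega$ we have $\vartheta=(T-t)|\xi|(1-\omega\cdot\hat\xi)$, which is non-stationary in $t$. Integrating by parts twice in $t$, we find:
\[
\Psi[\partial_t\tilde\psi_\lambda](\omega)=\int\frac{a_0(T,x_0,\xi)-e^{i\lambda T|\xi|(1-\omega\cdot\hat\xi)}}{1-\omega\cdot\hat\xi}\,h\,d\xi+O(\lambda^{-1}).
\]
The oscillating term is $O(\lambda^{-1})$, by an integration by parts in $|\xi|$. This proves (3).
\end{proof}

Below we write $\rho=|\xi|-\xi_1$. On the region $1\leq|\xi|\leq2$, $\rho\leq1$, and for functions of $|\xi|$ and $\rho$ only, Lebesgue measure on $\R^5$ is:
\begin{equation}\label{meas}
|\mathbb S^3|\,|\xi|\,\rho\,(2|\xi|-\rho)\,d|\xi|\,d\rho\ \sim\ \rho\,d|\xi|\,d\rho.
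\end{equation}
Thus $\rho^{-1}$ just fails to be square integrable. This is the origin of both examples.

\begin{proof}[Proof of Theorem \ref{sharp} (1)]
Fix a small $\epsilon$, take $x_0=0$, and let $T$ be large. The implicit constants below are independent of $\epsilon$ and $T$. Data are measured in $B^{5/2,1}\times B^{3/2,1}$.

\emph{The first wave.} Let $h_1=\epsilon(\log T)^{-1/2}\rho^{-1}$ on $\{1\leq|\xi|\leq2,\ T^{-1}\leq\rho\leq1\}$, and $h_1=0$ elsewhere. Set:
\[
\phi_1=\int\cos\big(x\cdot\xi+(T-t)|\xi|\big)\,|\xi|^{-1}h_1(\xi)\,d\xi.
\]
By \eqref{meas}, the data of $\phi_1$ have size $O(\epsilon)$, while:
\[
\Psi[\partial_t\phi_1](e_1)=\int\frac{1-\cos T\rho}{\rho}\,h_1\,d\xi\gtrsim\epsilon(\log T)^{1/2}.
\]
Since $|\nabla\partial_t\phi_1|\lesssim1$, the function $\Psi[\partial_t\phi_1]$ has Lipschitz constant $O(T^2)$. Let $\theta=T^{-2}$. For $|\omega-e_1|\leq4\theta$ we conclude that:
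\[
e^{\Psi[\partial_t\phi_1](\omega)}\gtrsim M:=\exp\big(c\,\epsilon(\log T)^{1/2}\big).
\]

\emph{The second wave.} Choose a bump function $h_2\geq0$, supported where $1<|\xi|<2$ and $2\theta\leq|\hat\xi-e_1|\leq4\theta$, with $\lp{h_2}{L^2}=\epsilon$ and $\int h_2\sim\epsilon\theta^2$. Apply Lemma \ref{wkb} with $b=\partial_t\phi_1$ and $h=h_2$. Let $\phi_2=\operatorname{Re}\psi_\lambda$ for a sufficiently large $\lambda$, which we now fix. Its data have size $O(\epsilon)$. If $|\omega-e_1|\leq\theta$, then $1-\omega\cdot\hat\xi\sim\theta^2$ on the support of $h_2$. Part (3) of the lemma gives:
\[
\Psi[\partial_t\phi_2](\omega)\geq c\,\epsilon M,\qquad|\omega-e_1|\leq\theta.
\]

\emph{The third wave.} Choose $h_3\geq0$ in the same way, but supported where $|\hat\xi-e_1|\leq\theta$. Apply Lemma \ref{wkb} with $b=\partial_t\phi_2$ and $h=h_3$, and take the real part for a sufficiently large frequency. We get a solution $\psi$ of \eqref{lin} with data of size $O(\epsilon)$. By part (2) of the lemma:
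\[
\psi(T,0)\gtrsim\epsilon\,T^{-4}\exp(c\,\epsilon M).
\]
Since $M/\log T\to\infty$, we have $\psi(T,0)>1$ if $T$ was chosen large enough.

\emph{Conclusion.} Give $\phi_3$ the Cauchy data of $\log(1-\psi)$. They are in $H^\infty$. They have size $O(\epsilon)$, because $B^{5/2,1}\subset L^\infty$ is a Banach algebra which acts boundedly on $B^{3/2,1}$ by multiplication. Multiply all three data sets by $\varphi(|x|/R)$. For large $R$ they still have size $O(\epsilon)$, and they are unchanged on $|x|\leq T$.

Suppose that \eqref{ex} had a smooth solution on $[0,T]\times\R^5$ with these data. Uniqueness for linear wave equations in the cone $|x|\leq T-t$ would give $e^{\phi_3(T,0)}=1-\psi(T,0)<0$, which is absurd. The rescaling $\phi(\Lambda t,\Lambda x)$ with $\Lambda=T/\epsilon$ replaces $T$ by $\epsilon$ and keeps the data of size $O(\epsilon)$. As $\epsilon$ is arbitrary, this proves (1).

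For type YM, differentiate \eqref{ex}. The vector $A=D\phi$ solves a system $\Box A=A\,DA$. Its data are in $C_c^\infty$. They are $O(\epsilon)$ in $B^{3/2,1}\times B^{1/2,1}$, because $B^{3/2,1}\cdot B^{3/2,1}\subset B^{1/2,1}$. A smooth solution $A$ on $[0,\epsilon]\times\R^5$ would be compactly supported, and equal to $D\phi$ for as long as $\phi$ exists. Then $D\phi$ would be bounded, and the classical continuation criterion would extend $\phi$ to $[0,\epsilon]$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp} (2)]
Take $\phi_3=0$ and:
\[
\phi_1=-\epsilon\int_{1\leq|\xi|\leq2,\ \rho\leq1/2}\frac{\cos(t|\xi|-x\cdot\xi)}{|\xi|\,\rho\,|\log\rho|}\,d\xi.
\]
By \eqref{meas}, the data are $O(\epsilon)$ in $H^s\times H^{s-1}$. With $x_0=Te_1$ we have:
\[
\Psi[\partial_t\phi_1](e_1)\sim\epsilon\int_0^{1/2}\frac{1-\cos T\rho}{\rho\,|\log\rho|}\,d\rho\to\infty\qquad\text{as }T\to\infty.
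\]
Apply parts (1) and (2) of Lemma \ref{wkb} with $h$ concentrated near the direction $e_1$, and use weak lower semicontinuity of the $\dot H^s$ norm. This shows that the linear map $\phi_2[0]\mapsto\phi_2(T)$, from $H^s\times H^{s-1}$ to $\dot H^s$, has norm at least $c_s\exp\Psi[\partial_t\phi_1](e_1)$. By the uniform boundedness principle, there are real data $\phi_2[0]$, as small as we like, for which $\lp{\phi_2(T)}{\dot H^s}$ is unbounded. Regularizing $\phi_2[0]$ shows that $(\phi_1,\phi_2,0)$ is the solution given by Theorem \ref{gwp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{class}]
That (2) implies (1) follows from Theorem \ref{gwp} for $n=5$. For $n\geq6$ it follows from the result \cite[Theorem 1.1]{S1} recalled in the introduction. For the converse there are three cases. The case $n=5$, $s=\frac52$, $q=1$ is Theorem \ref{sharp} (1). The other two are classical, and we include the short arguments.

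Suppose that $s<\frac n2$, or that $s=\frac n2$ and $q>1$. We use Nirenberg's example, which is \eqref{ex} with $\phi_1=\phi_2=0$. For $\phi_3[0]=(0,-g)$ we have $\psi(1,0)=(2\pi)^{-n}\int|\xi|^{-1}\sin|\xi|\,\widehat g\,d\xi$. The $L^2$ norm of $|\xi|^{-1}\sin|\xi|$ on $|\xi|\sim\lambda\geq1$ is comparable to $\lambda^{n/2-1}$, so this functional is unbounded on $B^{s-1,q}$. Hence arbitrarily small $g\in C_c^\infty$ give $\psi(1,0)>1$.

Suppose that $n\leq4$. We use Lindblad's equation $-\Box\phi=(\partial_t\phi-\partial_1\phi)^2$ and his domain of dependence argument \cite{Li}. With $x=(x_1,x')$, take:
\[
\phi(0)=0,\qquad\partial_t\phi(0)=T^{-1}\varphi(x_1)\,\varphi\big(|x'|/(2\sqrt T)\big).
\]
These data are $O(T^{(n-5)/4})$ in every $H^k$, and so tend to zero as $T\to\infty$. On the ball $|x-Te_1|\leq T$ they depend only on $x_1$, since $|x'|^2\leq2Tx_1$ there. In the cone over this ball, $z=\partial_t\phi-\partial_1\phi$ therefore solves $(\partial_t+\partial_1)z=z^2$. Thus $z(t,te_1)=(T-t)^{-1}$, and the solution blows up.
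\end{proof}

\end{document}
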